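\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\HH}{H}
\newcommand{\Torelli}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PML}{\mathcal{PML}}

\begin{document}

\begin{abstract}
We prove that regluing a Heegaard splitting of genus at least $3$ by a random word in any finite symmetric generating set of the Torelli group produces a Haken manifold, except with probability exponentially small in the length of the word. In particular, random homology spheres are Haken. In genus $2$ we prove the same for the whole mapping class group, once finitely many suitable elements have been added to any given generating set.
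\end{abstract}

\title{Random Homology Spheres Are Haken}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A closed orientable $3$-manifold is \emph{Haken} if it is irreducible and contains an embedded, two-sided, incompressible surface of positive genus. Every closed orientable $3$-manifold is made of two handlebodies and a mapping class, so questions about typical mapping classes lead to questions about typical $3$-manifolds. This paper is about one of the most basic of these: is a typical $3$-manifold Haken?

Typical mapping classes are by now well understood. Rivin \cite{Rivin} proved that a random word in the mapping class group fails to be pseudo-Anosov with exponentially small probability. Malestein and Souto \cite{MalSou}, and independently Lubotzky and Meiri \cite{LubMei}, proved this for the Torelli group. Maher \cite{MaherExp} extended it to all non-elementary subgroups, and Choi \cite{Choi} and Ding and Yang \cite{DingYang} have settled the corresponding problems for balls in Cayley graphs.

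The $3$-manifolds defined by random words were introduced by Dunfield and Thurston \cite{DT}. They are hyperbolic and their Hempel distance grows linearly, both for the mapping class group and for the Torelli group \cite{MaherHeeg,LMW}. These facts do not decide whether they are Haken. The first Betti number typically vanishes \cite{DT}, large distance rules out incompressible surfaces of bounded genus \cite{Hartshorn}, and there are non-Haken manifolds with splittings of arbitrarily large distance \cite{LiSmall}. As far as we know, the question has not been answered for any generating set of either group. We show that in the Torelli group the answer is always yes.

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\Mod(\Sigma)$ and Torelli group $\Torelli(\Sigma)$. Fix a Heegaard splitting $M=H_-\cup_\Sigma H_+$ of any closed orientable $3$-manifold. For $f\in\Mod(\Sigma)$, let $M_f$ be obtained by regluing $H_+$ so that its meridians are replaced by their images under $f$. Given a finite symmetric set $S\subset\Mod(\Sigma)$, we write $w_n=s_1\cdots s_n$, where the $s_t$ are independent and uniform in $S$. An event holds \emph{with overwhelming probability} if its probability is $1-O(c^n)$ for some $c<1$.

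\begin{theorem}\label{thm:torelli}
Let $g\geq3$ and let $S$ be any finite symmetric generating set of $\Torelli(\Sigma)$. With overwhelming probability $M_{w_n}$ is hyperbolic and Haken. Moreover there is $\kappa>0$ such that, with overwhelming probability, the least genus of a closed orientable incompressible surface in $M_{w_n}$ lies between $n/\kappa$ and $\kappa n$.
\end{theorem}

Finite generating sets exist by Johnson \cite{Johnson}. When $M=S^3$, the manifolds $M_{w_n}$ are the random integral homology spheres of \cite{LMW}. The proof applies equally to every finitely generated subgroup of $\Torelli(\Sigma)$ that contains the Johnson kernel.

One might suspect that this is a peculiarity of the Torelli group, and that in the original model of Dunfield and Thurston almost all manifolds are non-Haken, whatever the generating set. Our second theorem shows that this is false.

\begin{theorem}\label{thm:genus2}
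Let $g=2$ and let $A$ be any finite symmetric generating set of $\Mod(\Sigma)$. There is a finite symmetric set $\Phi\subset\Torelli(\Sigma)$ such that, for the generating set $S=A\cup\Phi$, the manifold $M_{w_n}$ is hyperbolic and Haken with overwhelming probability.
\end{theorem}

\begin{remark}
We do not know whether Theorem \ref{thm:genus2} holds without enlarging $A$, or whether it holds for $g\geq3$.
\end{remark}

Here is the idea. Lyon \cite{Lyon} built closed incompressible surfaces out of Seifert surfaces, and Finkelstein and Moriah \cite{FinMor} built them in plats that are highly twisted throughout. A random word is highly twisted in a few places only, and the surface must also get through all the other places. There we use homology. A curve that is null-homologous in $H_-$ bounds a surface of least genus, which is incompressible whatever the word looks like. We take one such surface in each handlebody. Their boundaries are not homologous, so they cannot be glued together. Their doubles can, however, be joined through a single highly twisted region, and the result is incompressible (Theorem \ref{thm:criterion}). For this, the region has to display the two given homology classes. In the Torelli group these classes never move, so one fixed subword does the job wherever it occurs without being cancelled.

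In the full mapping class group the classes do move. In genus $2$ we show that, at a highly twisted separating curve, the surface may reverse the sign of its class on one side of that curve. This is reminiscent of mutation \cite{Ruberman}. As in \cite{MalSou}, Margulis's Normal Subgroup Theorem then enters: these sign changes generate a subgroup of finite index in $\PSp(4,\Z)$, so we can use them to steer the classes back into a finite set.

\section{Background}\label{sec:background}

General references for this section are \cite{FarbMarg,MM1,MM2}.

\subsection{Curves and projections}
A \emph{curve} is an essential simple closed curve, usually taken up to isotopy. The curve graph $(\CC,d)$ of $\Sigma$ is Gromov hyperbolic, and pseudo-Anosov classes act on it loxodromically \cite{MM1}. We fix a base vertex $o\in\CC$.

For a nonseparating curve $a$, let $Y(a)$ be $\Sigma$ cut along $a$. For a separating curve $a$, let $Y(a)$ be the annulus with core $a$. In both cases $d_a(\alpha,\beta)$ denotes the diameter of the union of the projections of $\alpha$ and $\beta$ to the arc and curve graph of $Y(a)$. Writing $d_a(\alpha,\beta)$ includes the assertion that both projections are nonempty. There is a constant $B$ with the following properties.
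\begin{enumerate}
\item[(P1)] If every vertex of a geodesic from $\alpha$ to $\beta$ has nonempty projection to $Y(a)$, then $d_a(\alpha,\beta)\leq B$ \cite[Theorem 3.1]{MM2}. In particular this holds if $d(\alpha,a)\geq d(\alpha,\beta)+2$.
\item[(P2)] If $d(a,a')\geq3$ and $\beta$ has nonempty projection to $Y(a)$ and to $Y(a')$, then $d_a(a',\beta)\leq B$ or $d_{a'}(a,\beta)\leq B$ \cite[Theorem 4.3]{Behrstock}.
\item[(P3)] If $\lambda\in\PML(\Sigma)$ is minimal and filling and $a$ is given, then $d_a(\alpha,\lambda)\leq B$ for all curves $\alpha$ in some neighborhood of $\lambda$. Indeed, any Hausdorff limit of curves tending to $\lambda$ contains the support of $\lambda$.
\end{enumerate}

\subsection{Handlebodies}
For a handlebody $H$ with boundary $\Sigma$, let $\DD(H)\subset\CC$ be its set of meridians and let $L(H)$ be the kernel of $\HH_1(\Sigma,\Z)\to\HH_1(H,\Z)$. The set $\DD(H)$ is $Q$-quasiconvex, with $Q$ depending only on $\Sigma$ \cite{MM3}. The \emph{distance} of a splitting is the distance between its two sets of meridians. If it is at least $3$, the manifold is hyperbolic, by Hempel \cite{Hempel} and Perelman's geometrization theorem. If the manifold is irreducible and contains a closed orientable incompressible surface of genus $h\geq 1$, the distance is at most $2h$ \cite{Hartshorn}.

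\begin{lemma}\label{lem:distance}
Let $a$ be a nonseparating curve at distance at least $r\geq Q+2$ from both $\DD(H_-)$ and $\DD(H_+)$. If $d_a(m_-,m_+)>3B$ for some meridians $m_\pm$ of $H_\pm$, then the splitting has distance at least $2r$.
\end{lemma}

\begin{proof}
By quasiconvexity and (P1), each set of meridians projects to a set of diameter at most $B$ in $Y(a)$. By (P1) again, every geodesic from one set to the other has a vertex with empty projection. That vertex must be $a$.
\end{proof}

\subsection{Complete subgroups}
A subgroup $G<\Mod(\Sigma)$ is \emph{complete} if the fixed points of its pseudo-Anosov elements are dense in $\PML(\Sigma)$. The action of $\Mod(\Sigma)$ on $\PML(\Sigma)$ is minimal, so a normal subgroup with a pseudo-Anosov element is complete. This applies to $\Torelli(\Sigma)$ and to the Johnson kernel for all $g\geq2$.

If $G$ is complete and $U,V\subset\PML(\Sigma)$ are open and nonempty, then some pseudo-Anosov element of $G$ has its repelling point in $U$ and its attracting point in $V$. One takes $f^Nh^N$ with $N$ large, where $f$ and $h$ are independent, $f$ has its attracting point in $V$, and $h$ has its repelling point in $U$.

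Lubotzky, Maher and Wu show that, for a random walk on a complete subgroup, the splitting distance is at least linear with overwhelming probability. We need only the following consequence.

\begin{theorem}[Lubotzky--Maher--Wu \cite{LMW}]\label{thm:LMW}
Let $S$ be a finite symmetric set generating a complete subgroup, and let $H$ be a handlebody with boundary $\Sigma$. There is $\eta>0$ such that $d(w_no,\DD(H))\geq\eta n$ with overwhelming probability.
\end{theorem}

Apply this to the initial segments of the word and to the inverses of its final segments. After decreasing $\eta$ we obtain, with overwhelming probability,
\begin{equation}\label{eq:far}
d\bigl(w_to,\ \DD(H_-)\cup w_n\DD(H_+)\bigr)\geq\eta n\qquad\text{for all } n/4\leq t\leq 3n/4 .
\end{equation}

\section{Surfaces From Homology}\label{sec:pieces}

In this section we study the pieces into which the complement of our surface will be cut. All $3$-manifolds are compact and orientable, and $I=[0,1]$.

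A \emph{pattern} on a $3$-manifold $Z$ is a compact subsurface $\Pi\subset\partial Z$. The closure of $\partial Z\setminus\Pi$ is the \emph{free boundary}. A \emph{bigon} is a properly embedded disk whose boundary consists of one arc in $\Pi$ and one arc in the free boundary. It is \emph{essential} if its arc in $\Pi$ is essential in $\Pi$. The pair $(Z,\Pi)$ is \emph{tight} if the pattern and the free boundary are both incompressible and there is no essential bigon.

For example, an $I$-bundle over a surface without disk components is tight when the pattern is its vertical boundary. Both parts of the boundary are $\pi_1$-injective, and a spanning arc of a vertical annulus lifts to an arc joining the two horizontal boundary components of the universal cover.

\begin{lemma}\label{lem:glue}
Let $T\subset Z$ be a properly embedded two-sided surface. Suppose that $Z$ cut along $T$, with the copies of $T$ as pattern, is tight. Then $\partial Z$ is incompressible.
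\end{lemma}

\begin{proof}
Suppose not, and choose a compressing disk $D$ meeting $T$ in as few components as possible. Since $T$ is incompressible, the usual exchange of disks shows that there are no circles of intersection. If there are arcs, one that is outermost in $D$ cuts off a bigon, so it is inessential in $T$. Surger $D$ along an outermost disk in $T$ cut off by an arc of intersection. One of the two resulting disks has essential boundary, and it meets $T$ less than $D$ does. Hence $D$ misses $T$, contradicting the incompressibility of the free boundary.
\end{proof}

Next we consider products. Let $P$ be a compact connected orientable surface with $\partial P\neq\emptyset$ and $\chi(P)<0$. Arcs are taken up to homotopy with endpoints free to move in $\partial P$. Two curves $b_0,b_1\subset P$ are \emph{apart} if, whenever $\beta_0,\beta_1$ are essential simple arcs with $\beta_j$ disjoint from $b_j$, the geometric intersection numbers satisfy
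\[
i(\beta_0,\beta_1)>0,\qquad i(\beta_0,b_1)\geq3,\qquad i(\beta_1,b_0)\geq3 .
\]
Arguments by counting boundary compressions, like the next one, appear in \cite{Hartshorn,LiImages,MasSch}.

\begin{lemma}\label{lem:product}
Let $P_0,P_1\subset P$ be compact subsurfaces none of whose boundary components is null-homotopic in $P$. If there are components $b_j$ of $\partial P_j$ that are apart, then $P\times I$ with the pattern $(P_0\times0)\cup(P_1\times1)$ is tight.
\end{lemma}

\begin{proof}
We may assume that the $P_j$ lie in the interior of $P$. The pattern is $\pi_1$-injective. Suppose that $E$ is a compressing disk for the free boundary or an essential bigon. No disk in $\partial(P\times I)$ contains a boundary component of the pattern, so $\partial E$ is essential in $\partial(P\times I)$. It therefore cannot be isotoped into the top or the bottom.

Isotope $\partial E$ within the free boundary so that it crosses $\partial P\times I$ in vertical segments, as few as possible. It then has $k\geq1$ arcs in the top and $k$ arcs in the bottom. At most one of these meets the pattern. By symmetry we may assume that all arcs miss the pattern except possibly one bottom arc, which we call \emph{exceptional}. Arcs missing the pattern are essential in $P$, by minimality.

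If $k=1$, the bottom arc is homotopic to the top arc. The top arc misses $b_1$ and the bottom arc meets $b_0$ at most twice, a contradiction. So $k\geq2$.

Enclose the top arcs in disjoint thin rectangles in $P$, and let $\sigma$ be the union of the long sides of these rectangles. After removing circles, $E$ meets $\sigma\times I$ in arcs with both ends on the bottom. Surger $E$ repeatedly along arcs that are outermost in $\sigma\times I$. If such an arc has both ends on the same bottom arc, the surgery splits off a disk with boundary in $P\times0$, which we discard; no bottom arc changes its homotopy class. Otherwise we call the surgery a \emph{move}. A move splits one disk into two, each containing a top arc. It replaces two bottom arcs by two new ones, and the new arcs can be isotoped off all the old ones.

When no intersections remain, each disk lies over one rectangle. So there are $k$ disks, there have been $k-1$ moves, and the final bottom arcs are homotopic to the top arcs.

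Since $b_0$ and $b_1$ are apart, no non-exceptional bottom arc is homotopic to a top arc. Each of these $k-1$ arcs is therefore replaced at some move. Let $\beta_0$ be one that survives longest, and suppose that it is replaced at move $j$. Then $2j\geq k-1$. The later moves involve at most $2(k-1-j)\leq k-1$ arcs. Hence one of the $k$ arcs present just after move $j$ is never replaced, and it is homotopic to a top arc $\beta_1$. This gives $i(\beta_0,\beta_1)=0$, a contradiction.
\end{proof}

We now turn to spanning surfaces. An oriented multicurve in $\Sigma$ is \emph{standard} if it consists of one or more coherently oriented parallel copies of each of some disjoint curves with linearly independent homology classes. Cutting $\Sigma$ along it gives some annuli and one further component, the \emph{main component}.

Let $N$ be a handlebody with boundary $\Sigma$, or let $N=\Sigma\times I$. Choose a standard multicurve in each component of $\partial N$ so that their union is null-homologous in $N$. If $N$ is a handlebody, assume that every meridian meets the multicurve. A \emph{spanning surface} is a properly embedded oriented surface $R\subset N$ with this boundary and without closed components, whose Euler characteristic is maximal among all such surfaces. Spanning surfaces exist. They are incompressible, and they have no disk components.

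Let $Z$ be $N$ cut along $R$, with pattern $\partial N$ cut along $\partial R$. The manifold $Z$ is irreducible, and its pattern and free boundary are incompressible. The free boundary is the disjoint union of a positive and a negative copy of $R$. Every bigon therefore has a sign, and its arc in the pattern returns to the side of $\partial R$ from which it left. In particular, the arc of an essential bigon lies in a main component.

A \emph{guide} for a component of $\partial N$ is a curve $\gamma$ in that component which meets $\partial R$, is in minimal position with it, and satisfies the following. If $N$ is a handlebody, $\gamma$ is a meridian. If $N=\Sigma\times I$, the copy of $\gamma$ in the other boundary component can be isotoped off $\partial R$.

\begin{lemma}\label{lem:core}
Choose a guide for each component of $\partial N$. One can cut $Z$ along disjoint bigons, and discard some balls whose pattern is a single disk, to obtain a tight pair $(Z',\Pi')$ with the following property. For each main component $P$, with guide $\gamma$, some boundary component $b$ of $\Pi'\cap P$ is essential and nonperipheral in $P$, and is disjoint from an arc $\delta$ of $\gamma\cap P$ whose two ends lie on the same side of $\partial R$.
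\end{lemma}

We call $(Z',\Pi')$ a \emph{core} of $Z$.

\begin{proof}
The guide $\gamma$ bounds a disk, or an annulus whose other boundary component misses $R$. Since $R$ is incompressible, we can remove the circles of intersection with $R$ that bound disks in this disk or annulus. An outermost arc then cuts off a bigon whose arc $\delta$ in the pattern is a subarc of $\gamma$. This bigon is essential, by minimal position. If $N=\Sigma\times I$ we get two such bigons. Their arcs of intersection end on the free boundary, so surgery makes them disjoint without changing their arcs in the pattern.

Cut along these bigons, and keep cutting along essential bigons as long as there are any. The process stops, because a compact surface can be cut along essential arcs only finitely many times. Each new bigon can be pushed off the copies of the earlier ones, so we may regard all of them as disjoint bigons in $Z$. Cutting along a bigon preserves irreducibility and the incompressibility of the pattern and of the free boundary. A disk component of the final pattern thus lies in a ball with no other pattern. After discarding these balls we have a tight pair.

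Fix $P$, and assume that the bigon containing $\delta$ is positive; the other case is symmetric. Let $P^*$ be $P$ cut along the arcs of the positive bigons that meet it, and let $e$ be the number of these arcs. Suppose that a component $b$ of $\partial P^*$ is essential and nonperipheral in $P$. Then $b$ is made of positive arcs and positive parts of $\partial P$, so it is not affected by the negative bigons, and it is the required curve.

Suppose there is no such component. As $\delta$ is essential, no component of $P^*$ is isotopic to $P$. So $P^*$ consists of peripheral annuli and some number $t$ of disks, and
\[
t=\chi(P^*)=\chi(P)+e .
\]
Boundary compress $R$ along these $e$ bigons. In the relevant component of $\partial N$, the new boundary consists of $t$ trivial circles and of curves parallel to components of $\partial R$. Cap the trivial circles with disks, and cancel adjacent parallel curves of opposite orientation with annuli. By linear independence, the boundary that remains is isotopic to the original one.

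Now discard the closed components. A sphere among them contains one of the $t$ capping disks, because no component of $\partial R$ is null-homotopic in $N$. The resulting surface therefore has Euler characteristic at least
\[
\chi(R)+e+t-2t=\chi(R)-\chi(P)>\chi(R),
\]
contradicting the choice of $R$.
\end{proof}

\section{A Criterion for Being Haken}\label{sec:criterion}

The criterion involves a large constant $K_0$, depending only on $\Sigma$, which is fixed by the next lemma.

Suppose that $g=2$ and that $J$ is a separating curve, bounding one-holed tori $T_1$ and $T_2$. Write $x=x'+x''$ for the corresponding decomposition of a class $x\in\HH_1(\Sigma,\Z)$, and set $\iota_J(x)=x'-x''$. The involution $\iota_J$ is well defined up to sign. If $\iota_J(x)\neq\pm x$, then $x'$ and $x''$ are both nonzero, so $x$ is represented by parallel copies of a curve in $T_1$ together with parallel copies of a curve in $T_2$. We denote this standard multicurve by $\mu_J(x)$. Its main component is a four-holed sphere containing $J$. The point of the definition is that $\mu_J(x)$ and $\mu_J(\iota_Jx)$ differ only in their orientations.

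\begin{lemma}\label{lem:apart}
There is $K_0$ for which the following hold.
\begin{enumerate}
\item If $a$ is nonseparating and $b_0,b_1$ are nonperipheral curves in $Y(a)$ with $d_a(b_0,b_1)\geq K_0-2$, then $b_0$ and $b_1$ are apart in $Y(a)$.
\item Let $g=2$, let $P$ be the main component of some $\mu_J(x)$, and let $\gamma_0,\gamma_1$ be curves with $d_J(\gamma_0,\gamma_1)\geq K_0$. Let $b_j$ be a nonperipheral curve in $P$ that is disjoint from an arc $\delta_j$ of $\gamma_j\cap P$ with both ends on the same side of $\mu_J(x)$. Then $b_0$ and $b_1$ are apart in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because arcs and curves that meet at most twice are at bounded distance in the arc and curve graph.

For (2), make all curves geodesic. We claim that $\delta_j$ crosses $J$. Otherwise it lies in one of the two pairs of pants into which $J$ cuts $P$. The boundary of this pair of pants consists of $J$ and the two sides $u_+,u_-$ of a curve $u$, and $\delta_j$ joins, say, $u_+$ to itself. It separates $u_-$ from $J$, so every arc of $\gamma_j$ in the pair of pants that starts on $u_-$ ends on $u_+$. Then $\gamma_j$ has more endpoints on $u_+$ than on $u_-$, which is absurd.

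It follows that $b_j\neq J$, so $b_j$ crosses $J$. In the annular cover corresponding to $J$, let $\tilde P$ be the component of the preimage of $P$ containing the core. A lift of $b_j$ crossing the core stays in $\tilde P$. Some lift of $\gamma_j$ crosses the core and meets $\tilde P$ exactly in a lift of $\delta_j$. These two lifts are disjoint, so $d_J(b_j,\gamma_j)\leq3$. Thus $d_J(b_0,b_1)\geq K_0-6$, and $i(b_0,b_1)$ is large when $K_0$ is.

In a four-holed sphere, an essential arc $\beta$ is disjoint from exactly one nonperipheral curve, and that curve is a boundary component of a regular neighborhood of $\beta\cup\partial P$. So if $b_0$ and $b_1$ were not apart, $i(b_0,b_1)$ would be bounded by a universal constant.
\end{proof}

\begin{definition}
A \emph{junction} is a sequence $a_0,\dots,a_s$ of nonseparating curves, with $s\geq2$, in which consecutive curves are distinct and disjoint and
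\[
d_{a_i}(a_{i-1},a_{i+1})\geq K_0\qquad\text{for }0<i<s.
\]
\end{definition}

\begin{definition}\label{def:anchor}
Let $a,a'$ be distinct disjoint nonseparating curves, and let $H$ be a handlebody with boundary $\Sigma$. The pair $(a,a')$ is \emph{anchored} in $H$ if there are $p\geq0$, curves $\gamma_0,\dots,\gamma_{p+1}=a$, and homology classes $x_0,\dots,x_p$ such that:
\begin{enumerate}
\item $\gamma_0$ is a meridian, $d(\gamma_1,\DD(H))\geq3$, and $d(\gamma_i,\gamma_{i+1})\geq3$ for all $i$;
\item $x_0\in L(H)$ and $x_p=\pm[a]$;
\item $d_a(\gamma_p,a')\geq K_0$;
\item if $p>0$, then $g=2$, and for $1\leq i\leq p$ the curve $\gamma_i$ is separating,
\[
d_{\gamma_i}(\gamma_{i-1},\gamma_{i+1})\geq K_0,\qquad x_i=\pm\iota_{\gamma_i}(x_{i-1}),\qquad x_i\neq\pm x_{i-1}.
\]
\end{enumerate}
\end{definition}

Theorem \ref{thm:torelli} uses only the case $p=0$. It asks that $a$ be null-homologous in $H$ and at distance at least $3$ from all meridians, and that $a'$ be far in $Y(a)$ from some meridian.

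\begin{theorem}\label{thm:criterion}
Let $a_0,\dots,a_s$ be a junction such that $(a_0,a_1)$ is anchored in $H_-$ and $(a_s,a_{s-1})$ is anchored in $H_+$. Then $M=H_-\cup_\Sigma H_+$ contains a closed, two-sided, incompressible surface of positive genus.
\end{theorem}

\begin{proof}
We first build a surface in each handlebody, then assemble the closed surface, and finally check that it is incompressible.
\medskip

\noindent\textbf{The surfaces in the handlebodies.}
Use the notation of Definition \ref{def:anchor} for $H_-$. Write $H_-$ as a union of consecutive parts
\[
H_-=N_0\cup C_1\cup N_1\cup\dots\cup C_p\cup N_p\cup C_{p+1},
\]
where $N_0$ is a smaller copy of $H_-$ and the other parts are copies of $\Sigma\times I$. For $1\leq i\leq p$, let $\mu_i$ be the unoriented multicurve underlying both $\mu_{\gamma_i}(x_{i-1})$ and $\mu_{\gamma_i}(x_i)$. Let $\mu_{p+1}=a_0$.

In $C_i$ place the annuli $\mu_i\times I$. In $N_0$ place a spanning surface for $\mu_1$, oriented to represent $x_0$. For $i\geq1$, place in $N_i$ a spanning surface from $\mu_i$ to $\mu_{i+1}$, both oriented to represent $x_i$. The union is a properly embedded surface $R^-\subset H_-$, possibly nonorientable, with boundary $a_0$. None of its parts is a disk, so each of its components has nonpositive Euler characteristic. Construct $R^+\subset H_+$ with boundary $a_s$ in the same way.
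\medskip

\noindent\textbf{The closed surface.}
Divide $M$ into layers $M_0,\dots,M_s$, where $M_0=H_-$, $M_s=H_+$, and the others are copies of $\Sigma\times I$. Let $X_i\subset M_i$ be a regular neighborhood of $R^-$ if $i=0$, of $R^+$ if $i=s$, and of $a_i\times I$ otherwise. It meets each boundary component of $M_i$ in an annular neighborhood $\nu(a_i)$ of $a_i$. Let $W_i$ be the closure of $M_i\setminus X_i$.

Let $F$ be the boundary of the union of the $W_i$ with $i$ even and the $X_i$ with $i$ odd. It consists of the horizontal boundaries of the $I$-bundles $X_i$ and, between each two consecutive layers, a copy of $\Sigma\setminus(\nu(a_i)\cup\nu(a_{i+1}))$. So $F$ is a closed two-sided surface, all of its components have positive genus, and
\begin{equation}\label{eq:euler}
\chi(F)=2\chi(R^-)+2\chi(R^+)+s\,\chi(\Sigma).
\end{equation}
The manifold $V$ obtained by cutting $M$ along $F$ is made of the $X_i$ and the $W_i$, with $W_i$ glued to $X_{i\pm1}$ along $\nu(a_{i\pm1})$.
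\medskip

\noindent\textbf{Incompressibility.}
We must show that $\partial V$ is incompressible. Apply Lemma \ref{lem:core} in each $N_i$. As guides, use $\gamma_i$ on the boundary component carrying $\mu_{i+1}$ and, if $i\geq1$, use $\gamma_{i+1}$ on the one carrying $\mu_i$. These are guides by Definition \ref{def:anchor}(1), since $\gamma_j$ can be made disjoint from $\mu_j$. Do the same in $H_+$.

Remove from $V$ the neighborhoods of the bigons, and then the discarded balls. Each step removes a ball that meets the boundary of the current manifold in a disk, so the homeomorphism type of $V$ does not change. What remains is obtained by gluing the following pieces along their patterns.
\begin{itemize}
\item The $I$-bundles $X_i$, and the regions of the collars $C_i$ between parallel annuli. These are $I$-bundles with their vertical boundaries as patterns, so they are tight.
\item The cores, which are tight by Lemma \ref{lem:core}.
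\item The products $W_i=Y(a_i)\times I$ for $0<i<s$, with patterns $\nu(a_{i-1})$ and $\nu(a_{i+1})$ on the two ends. These are tight by Lemmas \ref{lem:apart}(1) and \ref{lem:product}.
\item The product $Y(a_0)\times I\subset C_{p+1}$. On one end its pattern is $\nu(a_1)$. On the other its pattern comes from a core, and has a boundary curve $b$ with $d_{a_0}(b,\gamma_p)\leq2$. Then $d_{a_0}(b,a_1)\geq K_0-2$, so this piece is tight by the same two lemmas.
\item The products $P\times I\subset C_i$ for $1\leq i\leq p$, where $P$ is the main component of $\mu_i$. Both patterns come from cores, with guides $\gamma_{i-1}$ and $\gamma_{i+1}$. These are tight by Lemmas \ref{lem:apart}(2) and \ref{lem:product}.
\end{itemize}
The corresponding pieces in $H_+$ are tight for the same reasons. By Lemma \ref{lem:glue}, $\partial V$ is incompressible, and hence so is $F$.
\end{proof}

\section{Genericity of Haken Manifolds}\label{sec:generic}

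We now show that a random word provides the curves required by Theorem \ref{thm:criterion}. That random words create large subsurface projections is known from Sisto and Taylor \cite{SisTay}. We also need to control homology classes and to have exponential estimates, and for this we use Schottky sets, in the manner of Gou\"ezel \cite{Gouezel}.

\begin{lemma}\label{lem:junction}
For any primitive classes $y,y'\in\HH_1(\Sigma,\Z)$ there is a junction with $[a_0]=\pm y$ and $[a_s]=\pm y'$.
\end{lemma}

\begin{proof}
The graph of nonseparating curves is connected \cite[Theorem 4.4]{FarbMarg}, so it contains a path $a_0,\dots,a_s$ with $s\geq2$ whose ends represent the given classes. For $i=1,\dots,s-1$ in turn, choose two separating curves $u,v$ of $\Sigma$ that fill $Y(a_i)$. The product of Dehn twists $T_uT_v^{-1}$ lies in $\Torelli(\Sigma)$, fixes $a_i$, and is pseudo-Anosov on $Y(a_i)$. Apply a high power of it to $a_{i+1},\dots,a_s$. This achieves the inequality at $a_i$ and preserves the earlier ones.
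\end{proof}

A \emph{station} is a junction or, when $g=2$, a separating curve. The \emph{marked curves} of a station are $a_0$ and $a_s$ in the first case, and the curve itself in the second. A pair $(\alpha,\beta)$ \emph{sees} a station \emph{with strength} $K$ if $d_\gamma(\alpha,\beta)\geq K$ for each marked curve $\gamma$ and, in the case of a junction, also
\[
d_{a_0}(\alpha,a_1)\geq K\qquad\text{and}\qquad d_{a_s}(a_{s-1},\beta)\geq K .
\]

\begin{lemma}\label{lem:open}
Let $G$ be complete, let $K>0$, and let $\LL$ be a finite list of stations. After replacing each station by a translate under some element of $G$, there are nonempty open sets $U,V\subset\PML(\Sigma)$ such that every pair of curves in $U\times V$ sees every station of $\LL$ with strength $K$.
\end{lemma}

\begin{proof}
Consider first a single station. By (P3) it suffices to find a pair of minimal filling laminations that sees it with strength $K+2B$. For a separating curve, take any such lamination and its image under a high power of the Dehn twist.

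For a junction, use a class that is pseudo-Anosov on $Y(a_0)$ to find three laminations whose projections to $Y(a_0)$ are very far from $a_1$ and from each other. Find three more in the same way for $Y(a_s)$ and $a_{s-1}$. Of the nine pairs, at most three are close in $Y(a_0)$ and at most three are close in $Y(a_s)$. Any other pair will do.

Now suppose that $U_1\times V_1$ works for $\LL_1$ and $U_2\times V_2$ works for $\LL_2$. Let $f\in G$ be a high power of a pseudo-Anosov class with repelling point in $U_2$ and attracting point in $V_1$. Then $U_1\cap fU_2$ and $V_1\cap fV_2$ are nonempty, and their product works for $\LL_1\cup f\LL_2$. The lemma follows by induction.
\end{proof}

We now attach stations to group elements. Let $G<\Torelli(\Sigma)$ be complete, and let $\LL$, $U$ and $V$ be as in Lemma \ref{lem:open} with $K=K_0+6B$. Translating by $G$ changes neither the homology classes of a junction nor the involution of a separating curve.

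Choose a pseudo-Anosov class $\psi\in G$ with repelling point in $U$ and attracting point in $V$, and let $\tau>0$ be its stable translation length in $\CC$. Given $k$, choose $h_1,\dots,h_k\in G$ such that the $2k$ images under the $h_i$ of the two fixed points of $\psi$ in $\partial\CC$ are distinct. For a positive integer $N$, put
\[
\varphi_i=h_i\psi^{2N}h_i^{-1},\qquad \LL_i=h_i\psi^N\LL,\qquad \Phi=\{\varphi_1^{\pm1},\dots,\varphi_k^{\pm1}\}.
\]
As $N$ varies, the points $\varphi_i^{\pm1}o$ trace out $2k$ quasigeodesic rays with distinct endpoints, so their pairwise Gromov products are bounded. By hyperbolicity there is therefore a constant $C$, independent of $N$, such that the following hold for large $N$.
\begin{enumerate}
\item[(S1)] We have $|d(o,\varphi_io)-2N\tau|\leq C$, and every curve of $\LL_i$ lies within $C$ of the midpoint of a geodesic from $o$ to $\varphi_io$.
\item[(S2)] Each curve $z$ blocks at most one element of $\Phi$, where $z$ \emph{blocks} $\varphi$ if $d(z,\varphi o)<d(z,o)+2N\tau-C$.
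\end{enumerate}
If $z$ does not block $\varphi_i$, the triangle inequality gives
\begin{equation}\label{eq:mid}
|d(z,\gamma)-d(z,o)-N\tau|\leq3C\qquad\text{for every curve $\gamma$ of $\LL_i$}.
\end{equation}
From now on $N$ is large. In particular $\Phi$ has $2k$ distinct elements.

Fix meridians $m_\pm$ of $H_\pm$. In a factorization $w=u\varphi_iv$, we call the middle factor \emph{active} if $u^{-1}m_-$ does not block $\varphi_i$ and $vm_+$ does not block $\varphi_i^{-1}$.

\begin{lemma}\label{lem:active}
If $\varphi_i$ is active in $w=u\varphi_iv$, then $(m_-,wm_+)$ sees every station of $u\LL_i$ with strength $K_0+4B$.
\end{lemma}

\begin{proof}
For large $N$ the pair $(\psi^{-N}h_i^{-1}o,\psi^Nh_i^{-1}o)$ lies in $U\times V$. Hence $(o,\varphi_io)$ sees the stations of $\LL_i$ with strength $K_0+6B$. Let $\gamma$ be a marked curve of one of them. By \eqref{eq:mid} and (P1) we have $d_\gamma(u^{-1}m_-,o)\leq B$. The same argument, from the other end of the geodesic in (S1), gives $d_\gamma(\varphi_ivm_+,\varphi_io)\leq B$. Now use the triangle inequality and translate by $u$.
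\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torelli}]
We use only that $S$ generates a complete subgroup $G$ of $\Torelli(\Sigma)$. By Lemma \ref{lem:junction} there is a junction with $[a_0]\in L(H_-)$ and $[a_s]\in L(H_+)$. Carry out the construction above with $\LL$ consisting of this junction and with $k=5$. Three of the $\varphi_i$ are represented by words in $S$ whose lengths have the same parity. After inserting cancelling pairs of letters, these three \emph{special} words have a common length $\ell$.

Divide the letters of $w_n$ between positions $n/4$ and $3n/4$ into $r$ blocks of length $\ell$, ignoring a bounded remainder. Put $\varepsilon=|S|^{-\ell}$. Each block is special with probability $3\varepsilon$, independently of the others. Conditionally on all earlier letters, the probability that a block is special and fails the first condition for being active is at most $\varepsilon$, by (S2). Conditionally on all later letters, the same bound holds for the second condition.

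Apply Azuma's inequality, in the appropriate direction, to each of these three counts. With overwhelming probability there are at least $\frac{11}{4}\varepsilon r$ special blocks and at most $\frac54\varepsilon r$ failures of each kind. So some special block is active. We may also assume \eqref{eq:far}.

By Lemma \ref{lem:active}, the pair $(m_-,w_nm_+)$ sees a junction $fa_0,\dots,fa_s$ with strength $K_0+4B$. Here $f=w_th_i\psi^N\in G$ for some $i$ and some $t$ between $n/4$ and $3n/4$. Since $f$ and $w_n$ act trivially on homology, $fa_0$ and $fa_s$ are null-homologous in the respective handlebodies of $M_{w_n}$. By \eqref{eq:far}, they are at distance at least $\eta n-O(1)$ from all meridians. For large $n$ both ends of the junction are therefore anchored, with $p=0$. Theorem \ref{thm:criterion} gives an incompressible surface $F$.

By Lemma \ref{lem:distance} the splitting has distance at least $2\eta n-O(1)$. Hence $M_{w_n}$ is hyperbolic, and so it is Haken. Hartshorn's inequality gives the lower bound on the genus.

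For the upper bound, note that for each element $\sigma$ of $S$, and for $\sigma=h_i\psi^N$, the curves $a_0$ and $\sigma a_0$ cobound a connected oriented surface in $\Sigma\times I$. Stack translates of these finitely many surfaces on top of a fixed surface bounded by $a_0$ in $H_-$. This shows that $fa_0$ bounds a surface of genus $O(n)$ in $H_-$, so $|\chi(R^-)|=O(n)$. Likewise $|\chi(R^+)|=O(n)$, and \eqref{eq:euler} finishes the proof.
\end{proof}

\section{The Full Mapping Class Group in Genus Two}\label{sec:genus2}

Let $g=2$ and let $A$ be as in Theorem \ref{thm:genus2}. In this section homology classes are primitive and are taken up to sign. The group $\PSp(4,\Z)$ acts transitively on them. Let $|y|$ be the distance from $y$ to a fixed class in the Schreier graph defined by $A$.

\begin{lemma}\label{lem:steer}
There are a finite set $\mathcal J$ of separating curves and integers $\rho,\ell\geq1$ with the following property. Whenever $|y|>\rho$, some product $e$ of at most $\ell$ involutions $\iota_J$, with $J\in\mathcal J$, satisfies $|ey|<|y|$.
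\end{lemma}

\begin{proof}
The involutions of all separating curves generate an infinite normal subgroup $E$ of $\PSp(4,\Z)$. By Margulis's theorem \cite{Margulis} it has finite index. So it is finitely generated, and hence generated by the $\iota_J$ with $J$ in some finite set $\mathcal J$.

Choose $\rho$ so that every coset of $E$ contains an element of $A$-length at most $\rho$. If $|y|>\rho$, there is $f$ of length at most $\rho+1$ with $|fy|=|y|-\rho-1$. Choose $h$ of length at most $\rho$ with $e=hf\in E$. Then $|ey|<|y|$. Only finitely many elements $e$ arise in this way, which gives $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus2}]
Let $\LL$ consist of the curves in $\mathcal J$ and, for each pair of classes with $|y|,|y'|\leq\rho$, a junction as in Lemma \ref{lem:junction}. Let $\Phi$ be given by the construction of Section \ref{sec:generic}, with $G=\Torelli(\Sigma)$. We first choose $k$ large in terms of $|A|$ and $\ell$, and then choose $N$ large. Put $S=A\cup\Phi$ and $\varepsilon=1/|S|$.
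\medskip

\noindent\textbf{Finding stations in the right order.}
Let $D_t=d(m_-,w_to)$. Call a time $t$ \emph{forward} if $s_t\in\Phi$ and $w_{t-1}^{-1}m_-$ does not block $s_t$. At a forward time, $D_t-D_{t-1}\geq\Delta$, where $\Delta=2N\tau-C$. At every time, $D_t-D_{t-1}\geq-2\Delta$, provided that $N$ is large.

Call $t$ \emph{fresh} if $D_{t-1}=\max_{j<t}D_j$. The nonnegative integer
\[
\Bigl\lceil\bigl(\max_{j\leq t}D_j-D_t\bigr)/\Delta\Bigr\rceil
\]
starts at $0$. It increases by at most $2$ at a time that is not forward, does not increase at a forward time, and decreases at a forward time that is not fresh. So the number of forward times that are not fresh is at most twice the number of times that are not forward.

Call $t$ \emph{usable} if $n/4\leq t\leq3n/4$, the time $t$ is fresh, and $s_t$ is an active factor $\varphi_i$ of $w_n$. Such a time is forward, and its stations are those of $w_{t-1}\LL_i$. By (S2) and Azuma's inequality, the following hold with overwhelming probability:
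\begin{itemize}
\item the number $b$ of letters from $A$ is at most $(|A|+1)\varepsilon n$;
\item at most $(|A|+2)\varepsilon n$ times are not forward;
\item at least $\frac12(k-3)\varepsilon n$ letters between positions $n/4$ and $3n/4$ are active.
\end{itemize}
Assume these and \eqref{eq:far}. If $k$ is large enough, there are then at least $4\ell(|A|+1)\varepsilon n$ usable times.

Put $m=w_nm_+$. Let $\gamma$ and $\gamma'$ be marked curves of stations at usable times $t<t'$. Since $D_{t'-1}\geq D_{t-1}+\Delta$, inequality \eqref{eq:mid} gives $d(m_-,\gamma')\geq d(m_-,\gamma)+3$. By (P1), $d_{\gamma'}(m_-,\gamma)\leq B$. Lemma \ref{lem:active} then gives $d_{\gamma'}(\gamma,m)>B$, and we may apply (P2). In summary,
\begin{equation}\label{eq:order}
d(\gamma,\gamma')\geq3,\qquad d_{\gamma'}(m_-,\gamma)\leq B,\qquad d_\gamma(\gamma',m)\leq B .
\end{equation}

\noindent\textbf{Steering the homology classes.}
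Divide the usable times into consecutive groups of $\ell$, ignoring the remainder. A group is \emph{clean} if no letter from $A$ occurs between its first and last times. All but at most $b$ groups are clean. The action of $w_t$ on homology is constant along a clean group. At each of its times, and for each $J\in\mathcal J$, there is a station whose involution is $w_t\iota_Jw_t^{-1}$.

Start with a fixed class $x\in L(H_-)$ and read the word from left to right, keeping track of $y=w_t^{-1}x$. A letter from $\Phi$ does not change $y$, and a letter from $A$ increases $|y|$ by at most $1$. On reaching a clean group with $|y|>\rho$, we modify $x$ so as to decrease $|y|$. To do this we apply the involutions given by Lemma \ref{lem:steer}, using at most one station at each time of the group and omitting any involution that fixes the current class. Since $|y|$ is never negative, at most $b+O(1)$ clean groups are reached with $|y|>\rho$.

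Separately, run the same process from right to left. It starts with the class $x'=w_nx_+$, for a fixed $x_+\in L(H_+)$, and keeps track of $y'=w_t^{-1}x'$. Again at most $b+O(1)$ clean groups are reached with $|y'|>\rho$.

For large $n$ the number of groups exceeds $3b$ by an amount linear in $n$. So some clean group is reached by the first process with $|y|\leq\rho$ and by the second with $|y'|\leq\rho$. Stop both processes there. Among the stations at the first time of this group is a junction $a_0,\dots,a_s$ with $[a_0]=x$ and $[a_s]=x'$, where $x$ and $x'$ now denote the current classes.
\medskip

\noindent\textbf{Applying the criterion.}
Let $\gamma_1,\dots,\gamma_p$ be the separating curves used by the first process before it stopped. Put $\gamma_0=m_-$ and $\gamma_{p+1}=a_0$, and let $x_0,\dots,x_p$ be the successive values of $x$. We check that these data anchor $(a_0,a_1)$ in $H_-$.

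The homological conditions of Definition \ref{def:anchor} hold by construction. Condition (1) follows from \eqref{eq:far} and \eqref{eq:order}. Finally, Lemma \ref{lem:active} and \eqref{eq:order} give
\[
d_{\gamma_i}(\gamma_{i-1},\gamma_{i+1})\geq d_{\gamma_i}(m_-,m)-2B\geq K_0
\]
for $1\leq i\leq p$, and
\[
d_{a_0}(\gamma_p,a_1)\geq d_{a_0}(m_-,a_1)-B\geq K_0 .
\]
In the same way, the second process anchors $(a_s,a_{s-1})$ in the other handlebody of $M_{w_n}$, starting from the meridian $m$.

By Theorem \ref{thm:criterion}, $M_{w_n}$ contains a closed two-sided incompressible surface of positive genus. By Lemma \ref{lem:distance}, applied to $a_0$, it is hyperbolic. Hence it is Haken.
\end{proof}

\end{document}
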